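\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{situation}[definition]{Situation}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{question}[definition]{Question}

\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\fh{\mathfrak{h}}
\def\fs{\mathfrak{s}}
\def\fu{\mathfrak{u}}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\At}{At}
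\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}

\title[An exact Grauert--M\"ulich theorem]{An exact Grauert--M\"ulich theorem and interpolation for rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over the complex numbers, we determine the restriction of an arbitrary vector bundle on a rationally connected variety to a general curve of large degree, in any family whose evaluation map has irreducible general fiber. It is the general bundle with a certain structure group, which for a sufficiently stable bundle is the holonomy group. The bounds are explicit, and involve only the rank and the genus. We deduce that, in large degree, fibrations and Hermitian symmetric spaces are the only obstructions to interpolation at prescribed points of the curve.
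\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Interpolation at prescribed points}

We work over $\bC$. Let $X$ be a smooth projective variety of dimension $r\ge2$, and let $C$ be a smooth projective curve of genus $g$. The case of most interest is $C=\bP^1$. A \emph{family} is an irreducible component $\cM$ of $\Mor(C,X)$. Throughout, $f$ denotes a general member of $\cM$, and $\beta$ its class. We study the following question.

\begin{question}\label{q:interpolation}
Let $p_1,\ldots,p_n\in C$ and $x_1,\ldots,x_n\in X$ be general points. Does some map in $\cM$ send $p_i$ to $x_i$ for every $i$?
\end{question}

Write $n_{\max}$ for the largest $n$ for which the answer is yes. If $H^1(f^*T_X)=0$, then comparing the dimensions of $\cM$ and $X^n$ gives
\begin{equation}\label{eq:expected}
n_{\max}\le\left\lfloor\frac{-K_X\cdot\beta}{r}\right\rfloor+1-g.
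\end{equation}
The inequality can be strict. We will identify the possible reasons for this when $\beta$ is large, on an arbitrary $X$.

\subsection{Restricted bundles}

Assume still that $H^1(f^*T_X)=0$. By generic smoothness, $n\le n_{\max}$ if and only if $H^1(f^*T_X(-p_1-\cdots-p_n))=0$. Question \ref{q:interpolation} is therefore subsumed by the next one.

\begin{question}\label{q:bundles}
\,
\begin{enumerate}
\item[(a)] Given a vector bundle $\cE$ on $X$, what is $f^*\cE$?
\item[(b)] In particular, what is $f^*T_X$?
\end{enumerate}
\end{question}

A vector bundle on $\bP^1$ is \emph{balanced} if the degrees of any two of its line bundle summands differ by at most 1. If $f^*T_X$ is balanced, then equality holds in \eqref{eq:expected}.

For a vector bundle on $C$, we write $\mu_{\min}$ and $\mu_{\max}$ for its smallest and largest Harder--Narasimhan slopes. For a torsion-free sheaf $\cE$ on $X$, we write $\mu(\cE)=(c_1(\cE)\cdot\beta)/\rk\cE$, and stability refers to this slope. A \emph{quotient} of such a sheaf is always non-zero and torsion-free.

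\begin{definition}\label{def:large}
We say that the family $\cM$ is
\begin{enumerate}
\item[(i)] \emph{free} if $\mu_{\min}(f^*T_X)\ge2g$;
\item[(ii)] \emph{connected} if it is free and, for general $(p,x)\in C\times X$, the locus of maps in $\cM$ sending $p$ to $x$ is irreducible;
\item[(iii)] \emph{$N$-large} if it is connected, $\mu_{\min}(f^*T_X)\ge N$, and $\beta\cdot D\ge N$ for every prime divisor $D\subset X$.
\end{enumerate}
\end{definition}

Connectedness is the customary hypothesis in theorems of Grauert--M\"ulich type, and is automatic for free families on rational homogeneous spaces. Large families exist on every rationally connected variety. On a Fano variety of Picard number one, every connected family of high enough degree is $N$-large. See Lemma \ref{lem:large} for these statements.

\subsection{Earlier results}

For some varieties, Question \ref{q:bundles}(b) has been answered in every degree.

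\begin{theorem}\label{thm:known}
Let $C=\bP^1$.
\begin{enumerate}
\item[(a)] \cite{ramella,larson} If $X=\bP^r$, then $f^*T_X$ is balanced.
\item[(b)] \cite{cl} If $X=\Bl_{\bP^s}(\bP^r)$, then $f^*T_X$ is balanced, unless the tangent sequence of $X\to\bP^{r-s-1}$ splits along $f$ with unbalanced sum.
\item[(c)] (see \cite{clv}) If $X=\Gr(a,a+b)$ and $f$ has degree $d$, then $f^*T_X$ is balanced if and only if $a\mid d$ or $b\mid d$.
\end{enumerate}
\end{theorem}

Part (b), due to Cela and Lian, is the starting point of this paper. Mioranci \cite{mioranci} has found the degrees in which a general hypersurface contains a rational curve with balanced restricted tangent bundle, and So \cite{so} computes $f^*T_X$ for a given curve in a toric variety from a collection of matrix pencils. See \cite{clv_survey} for a survey. All of these works depend on an explicit description of $X$.

For arbitrary $X$ and $\cE$, there is the Grauert--M\"ulich theorem.

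\begin{theorem}\label{thm:GM}\cite{gm,spindler,prt,lr}
Let $\cM$ be a connected family of rational curves, and let $\cE$ be semistable. If $f^*\cE\cong\bigoplus\cO(a_i)$ with $a_1\le\cdots\le a_m$, then $a_{i+1}-a_i\le1$ for all $i$.
\end{theorem}

In this way, Lehmann and Riedl \cite{lr} determine $f^*T_X$ up to a bounded error; see \cite{lrt} for higher genus. The error in Theorem \ref{thm:GM} does not go away as the degree grows. For instance, by Theorem \ref{thm:known}(a), the stable bundle $\Sym^{m-1}T_{\bP^2}$ has $m$ distinct summands on a general rational curve of any odd degree.

\subsection{Obstructions to balancedness of vector bundles}

We now state our results. The last example is explained by a reduction of structure group, to the image of $\GL_2$ in $\GL_m$. Our main theorem is that, in large degree, such a reduction accounts for all of the special behavior of $f^*\cE$.

An open subset of $X$ is \emph{big} if its complement has codimension at least 2. A general member of a free family lies in any given big open set. If $P$ is a principal $H$-bundle over such a set, then we say that $f^*P$ is a \emph{general $H$-bundle} if the classifying map
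\[
\cM\dashrightarrow\Bun_H(C),\qquad f\mapsto f^*P,
\]
is smooth at $f$. The map then dominates a component of $\Bun_H(C)$. When $H=\GL_m$, we speak of a \emph{general vector bundle}; on $\bP^1$, such a bundle is balanced. Set
\[
N_m:=10m^2(m^2+g).
\]

\begin{theorem}\label{thm:main}
Let $\cE$ be a torsion-free sheaf of rank $m$ on $X$, and suppose that $\cM$ is $N_m$-large. Then, over a big open set, the frame bundle of $\cE$ has a reduction $P$ to a connected algebraic subgroup $H\subset\GL_m$, such that $f^*P$ is a general $H$-bundle.
\end{theorem}

There is no stability assumption, and $N_m$ does not depend on $X$ or on the Chern classes of $\cE$. We can identify $H$ when $\cE$ is stable with some room to spare.

\begin{definition}\label{def:isolated}
A quotient $\cQ$ of $\cE$ is \emph{$N$-isolated} if every other quotient of $\cE$ has slope at least $\mu(\cQ)+N$. We say that $\cE$ is \emph{$N$-stable} if it is an $N$-isolated quotient of itself.
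\end{definition}

Distinct slopes of sheaves of rank at most $m$ differ by at least $1/m^2$. Hence, if the last Harder--Narasimhan quotient of $\cE$ is stable, then it becomes $N$-isolated when $\beta$ is multiplied by any integer $k\ge m^2N$.

A cocharacter $\lambda$ of a connected reductive group $H$ is \emph{minuscule} if $|\langle\lambda,\alpha\rangle|\le1$ for every root $\alpha$. Each class in $\pi_1(H)$ contains exactly one dominant minuscule cocharacter.

\begin{theorem}\label{thm:stable}
In Theorem \ref{thm:main}, suppose that $\cE$ is $N_m$-stable. Then, $H$ can be taken to be the \emph{holonomy group} of $\cE$, that is, the smallest reductive group, up to conjugacy, to which the structure group of $\cE$ reduces over a big open set. This group acts irreducibly on $\bC^m$. If $C=\bP^1$, then
\begin{equation}\label{eq:splitting}
f^*\cE\cong\cO(\langle\lambda,\chi_1\rangle)\oplus\cdots\oplus\cO(\langle\lambda,\chi_m\rangle),
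\end{equation}
where the $\chi_i$ are the weights of $H$ on $\bC^m$, and $\lambda$ is the dominant minuscule cocharacter representing the topological type of $f^*P$.
\end{theorem}

For a vector bundle that is stable with respect to an ample class, this is the holonomy group of Balaji and Koll\'ar \cite[Theorem 1(4)]{bk}. On projective space, we obtain the following.

\begin{corollary}\label{cor:Pr}
Let $\cE$ be a stable bundle of rank $m$ on $\bP^r$. Then, \eqref{eq:splitting} holds for a general rational curve of any degree $d\ge10m^6$. If $m$ is a prime not dividing $c_1(\cE)$, then $f^*\cE$ is balanced for all such $d$.
\end{corollary}

\subsection{Tangent bundles}

Parts (b) and (c) of Theorem \ref{thm:known} exhibit two ways in which $f^*T_X$ can be unbalanced: $X$ may have a fibration whose base has small slope, or $X$ may be a Hermitian symmetric space. In large degree, there is no third way. By a \emph{symmetric space}, we will always mean a compact irreducible Hermitian symmetric space of rank at least 2. These are listed in Proposition \ref{prop:table}.

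\begin{theorem}\label{thm:tangent}
Suppose that $\cM$ is $3rN_r$-large. Then, at least one of the following holds.
\begin{enumerate}
\item[(a)] $f^*T_X$ is a general vector bundle, and equality holds in \eqref{eq:expected}.
\item[(b)] $X$ is a symmetric space.
\item[(c)] There is a dominant rational map $X\dashrightarrow B$, with $0<\dim B<r$, whose saturated relative tangent sheaf satisfies $\mu(T_X/T_{X/B})<\mu(T_X)+N_r$.
\end{enumerate}
\end{theorem}

We also answer Question \ref{q:interpolation} in the presence of fibrations, provided that one quotient of $T_X$ is distinctly the worst.

\begin{theorem}\label{thm:count}
Suppose that $\cM$ is $N_r$-large, and that $T_X$ has an $N_r$-isolated quotient $\cQ$. Then, one of the following holds.
\begin{enumerate}
\item[(a)] $f^*\cQ$ is a general vector bundle, and
\[
n_{\max}=\lfloor\mu(\cQ)\rfloor+1-g.
\]
\item[(b)] There is a smooth map $\pi$ from a big open subset of $X$ to a symmetric space $S$, such that $\cQ=\pi^*T_S$. If $\cQ=T_X$, then $X\cong S$. If $C=\bP^1$, then $f^*\cQ$ is given by Proposition \ref{prop:table} with $d=\deg(\pi\circ f)$, and $n_{\max}-1$ is the smallest degree of a summand.
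\end{enumerate}
\end{theorem}

On a Fano variety of Picard number one, we measure degrees against the ample generator of the Picard group.

\begin{corollary}\label{cor:fano}
Let $X$ be a Fano variety of Picard number one with stable tangent bundle.
\begin{enumerate}
\item[(a)] Suppose that $X$ is not a symmetric space. Then, for every connected family of degree $d\ge10r^4(r^2+g)$, the bundle $f^*T_X$ is general, and equality holds in \eqref{eq:expected}. In particular, in every sufficiently large degree in which $X$ has a free rational curve, it has one with balanced restricted tangent bundle.
\item[(b)] If $X$ is a symmetric space and $C=\bP^1$, then \eqref{eq:expected} is strict in infinitely many degrees.
\end{enumerate}
\end{corollary}

Part (a) applies to \emph{every} smooth Fano complete intersection of dimension at least 3 other than a quadric, as these have stable tangent bundle \cite{pw}. It also applies to every K\"ahler--Einstein Fano variety of Picard number one that is not a symmetric space, for instance to the remaining rational homogeneous spaces of Picard number one.

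Unlike the results of \cite{cl}, ours say nothing about small degrees, normal bundles, or positive characteristic. We have not tried to optimize the constants.

\subsection{Methods}

We do not degenerate the curve. Instead, we apply the Grauert--M\"ulich argument to the \emph{Atiyah bundle} $\cA$ of $\cE$, rather than to $\cE$. The cokernel of the differential of the classifying map is $H^1(f^*\cA)$, so the failure of $f^*\cE$ to be general is due to the small slopes of $f^*\cA$. On the other hand, $f^*\cA$ surjects onto the very positive bundle $f^*T_X$. This forces a gap among its slopes, and the part above the gap descends to a Lie subalgebroid of $\cA$. We integrate it to the reduction $P$ by applying the algebraicity theorem of Bogomolov--McQuillan and Bost \cite{bm,bost} on the variety of isomorphisms between fibers of $\cE$.

The descent step is standard \cite{prt,lr,lrt}, as is Miyaoka's slope argument for closure under the bracket. Ran and Clemens \cite{rc} used the Harder--Narasimhan filtration of the Atiyah bundle of a line bundle, for a different purpose. For tangent bundles, we follow Hwang and Mok \cite{hm}, who characterized symmetric spaces among uniruled manifolds by their irreducible reductive structures. Their theorem gives the case $\cQ=T_X$ of Proposition \ref{prop:transverse}; see \cite{bd} for related results on transverse geometries.

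\subsection{Plan of paper}
We collect preliminaries in \S\ref{sec:prelim}, and compute the effect of each obstruction in \S\ref{sec:obstructions}. Theorem \ref{thm:main} is proven in \S\ref{sec:reduction}, and Theorem \ref{thm:stable} in \S\ref{sec:stable}. We treat tangent bundles and Question \ref{q:interpolation} in \S\ref{sec:tangent}.

\section{Preliminaries}\label{sec:prelim}

In this section, we prove the form of the Grauert--M\"ulich theorem that we need, and check that large families exist. We then state the results on Atiyah bundles, foliations, and $H$-structures that will be quoted.

\subsection{Generalities on slopes}

We use the following facts without comment. The invariants $\mu_{\min}$ and $\mu_{\max}$ of bundles on $C$ are additive under tensor product. If $\mu_{\min}(E)>\mu_{\max}(E')$, then every map $E\to E'$ is zero. If $\mu_{\min}(E)>2g-2$, then $H^1(E)=0$.

If $\cM$ is free, then $H^1(f^*T_X(-p))=0$ for all $p\in C$. Thus, $\cM$ is smooth at $f$, and
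\[
e\colon C\times\cM\to C\times X,\qquad(p,f)\mapsto(p,f(p)),
\]
is smooth along $C\times\{f\}$. It follows that a general $f$ avoids any given closed subset of codimension at least 2, and meets any given prime divisor transversally. Moreover, a map of torsion-free sheaves on $X$ is zero if its pullback under a general $f$ is zero.

\subsection{Descent of the Harder--Narasimhan filtration}

\begin{lemma}[{cf.\ \cite[\S3]{prt}, \cite[\S3]{lrt}}]\label{lem:descent}
Suppose that $\cM$ is connected, and let $\cE$ be a torsion-free sheaf on $X$. Let $S_f\subset f^*\cE$ be a term of the Harder--Narasimhan filtration with
\[
\mu_{\min}(S_f)>\mu_{\max}(f^*\cE/S_f)+2.
\]
Then, there is a saturated subsheaf $\cE'\subset\cE$ such that $f^*\cE'=S_f$ for general $f$.
\end{lemma}

\begin{proof}
Shrink $\cM$ so that $e$ is smooth, the pullback $\widetilde\cE$ of $\cE$ to $C\times\cM$ is locally free, and the $S_f$ form a subbundle $\cS\subset\widetilde\cE$ \cite[Theorem 2.3.2]{hl}. The bundle $\widetilde\cE$ is trivial on the fibers of $e$, and differentiating $\cS$ along these fibers gives a map of bundles
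\[
T_e\to\Hom(\cS,\widetilde\cE/\cS).
\]
On $C\times\{f\}$, the target has $\mu_{\max}<-2$, and the source is the kernel of $H^0(f^*T_X)\otimes\cO_C\to f^*T_X$. This kernel has $\mu_{\min}\ge-2$. Indeed, if $g=0$, then it is a sum of copies of $\cO(-1)$. If $g>0$, then the bound holds for the kernel of the evaluation map of any bundle with $\mu_{\min}\ge2g$, by \cite[Theorem 1.2, Corollary 1.3]{butler}. The map is therefore zero.

Because the general fiber of $e$ is irreducible, $\cS$ is generically the pullback of a saturated subsheaf $\cE''\subset\pr_X^*\cE$ on $C\times X$. The graph of a general $f$ avoids the locus where $\cE''$ is not a subbundle, so $\cE''$ restricts to $S_f$ on this graph.

It remains to remove the dependence on the point of $C$. If $g>0$, then $f^*T_X$ is ample, so $H^0(\Omega_X)=0$. Hence, for any $g$, we have $\Pic(C\times X)=\Pic(C)\times\Pic(X)$. Write $\det\cE''=L_C\boxtimes L_X$. For general $x$, the restriction of $\cE''$ to $C\times\{x\}$ is a subbundle of a trivial bundle, so $\deg L_C\le0$. Let $\cE'\subset\cE$ be the saturation of the restriction of $\cE''$ to $\{p\}\times X$, for one general $p$. Then,
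\[
\deg f^*\cE'=\deg f^*L_X\ge\deg f^*L_X+\deg L_C=\deg S_f.
\]
A term of the Harder--Narasimhan filtration is the unique subsheaf of maximal degree among those of its rank, so $f^*\cE'=S_f$.
\end{proof}

\begin{corollary}\label{cor:GM}
Suppose that $\cM$ is connected, and let $\cE$ be torsion-free of rank $m$.
\begin{enumerate}
\item[(a)] There are saturated subsheaves $0=\cE_0\subset\cdots\subset\cE_k=\cE$ such that each $f^*\cE_i$ is a term of the Harder--Narasimhan filtration of $f^*\cE$, and each $f^*(\cE_i/\cE_{i-1})$ satisfies $\mu_{\max}-\mu_{\min}\le2m-2$.
\item[(b)] If $\cE$ is semistable, then $\mu_{\max}(f^*\cE)-\mu_{\min}(f^*\cE)\le2m-2$.
\item[(c)] If every quotient of $\cE$ has slope at least $t$, then $\mu_{\min}(f^*\cE)\ge t-(2m-2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Lemma \ref{lem:descent} wherever two consecutive slopes of $f^*\cE$ differ by more than 2. In (b), we must have $k=1$. For (c), consider $\cE/\cE_{k-1}$.
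\end{proof}

\subsection{Large families}

\begin{lemma}\label{lem:large}
Let $N\ge\max(1,2g)$.
\begin{enumerate}
\item[(a)] On a rational homogeneous space, every free family is connected. On $\bP^r$, every family of degree $d\ge N$ is $N$-large.
\item[(b)] Let $X$ be Fano of Picard number one. Then, every connected family of degree $d\ge r(N+2r)$ is $N$-large. If $d\ge m^2N$, then every stable sheaf of rank $m$ is $N$-stable.
\item[(c)] Let $X$ be rationally connected. Then, there is a class $\beta_0$ of very free rational curves such that, for every class $\beta_1$ of free rational curves, some connected family of rational curves has class $\beta_0+\beta_1$. Moreover, $X$ has $N$-large families of rational curves.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Evaluation at $p$ makes $\cM$ a homogeneous fiber bundle over $X$. The stabilizer of a point of $X$ is connected, so it preserves each component of the fiber. As $\cM$ is irreducible, so is the fiber. On $\bP^r$, the Euler sequence gives $\mu_{\min}(f^*T_X)\ge d$.

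(b) Every quotient of $T_X$ has positive degree on a very free rational curve, hence has slope at least $d/r$. Now, apply Corollary \ref{cor:GM}(c). The second claim holds because distinct slopes differ by at least $d/m^2$.

(c) By \cite[Theorem 6, Corollary 7]{kollar}, there is an irreducible, dominant family $W$ of very free rational curves with the following property: if $Y$ is an irreducible variety dominating $X$, then the fiber product of $Y$ with a general member of $W$ is irreducible. Let $\beta_0$ be the class of these curves.

A general member of $W$ can be glued to a free curve of class $\beta_1$. Choose a component of the space of stable maps that contains such a union for a general member of $W$. Let $\cC$ be the universal curve over the open part of this component on which the pullback of $T_X$ is globally generated. Then, $\cC$ is smooth and irreducible, and its general fiber is a free rational curve. Let $Y$ be the normalization of $X$ in the algebraic closure of $\bC(X)$ inside $\bC(\cC)$. Because $\cC$ is normal, $\cC\to X$ factors through the finite map $Y\to X$. Thus, a general member of $W$ lifts to $Y$, which forces $Y=X$. The general fiber of $\cC\to X$ is therefore irreducible. As the stabilizer of a point in $\Aut(\bP^1)$ is connected, the corresponding component of $\Mor(\bP^1,X)$ is a connected family.

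For the last claim, choose a very free class $\beta'$ for which the prime divisors $D$ with $\beta'\cdot D=0$ span a subspace of $N^1(X)$ of the least possible dimension. There are no such $D$, for otherwise we could lower the dimension by adding a very free curve that meets $D$ and is not contained in it. Take $\beta_1=(N+2r)\beta'$, and apply Corollary \ref{cor:GM}(c).
\end{proof}

\subsection{Atiyah bundles}

Let $H$ be a linear algebraic group, and let $P\to U$ be a principal $H$-bundle over a smooth variety. Its \emph{Atiyah bundle} $\At(P)=T_P/H$ is the sheaf of invariant vector fields on $P$. It carries a Lie bracket, and sits in an exact sequence
\begin{equation}\label{eq:atiyah}
0\to\ad(P)\to\At(P)\to T_U\to0.
\end{equation}
If $P'\subset P$ is a reduction of structure group, then $\At(P')\subset\At(P)$, with quotient $\ad(P)/\ad(P')$.

\begin{lemma}\label{lem:KS}
Let $h\colon C\to U$ be a map with $H^1(h^*\At(P))=0$. Then, the classifying map $\Mor(C,U)\to\Bun_H(C)$ is smooth at $h$.
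\end{lemma}

\begin{proof}
We have $H^1(h^*T_U)=0$, so the source is smooth at $h$. The target is a smooth stack. Given $v\in H^0(h^*T_U)$, local lifts of $v$ to $h^*\At(P)$ locally trivialize the induced first-order deformation of $h^*P$. The differential of the classifying map is thus, up to sign, the connecting map $H^0(h^*T_U)\to H^1(h^*\ad(P))$ of \eqref{eq:atiyah}. It is surjective by hypothesis.
\end{proof}

\subsection{Foliations and $H$-structures}

\begin{theorem}[{\cite{bm,bost}, see \cite[Theorem 1]{kst}}]\label{thm:BM}
Let $Z$ be a smooth quasi-projective variety, let $\cF\subset T_Z$ be a subbundle closed under the bracket, and let $h\colon C\to Z$ be a map such that $h^*\cF$ is ample. Then, the leaf through any point of $h(C)$ is algebraic, in the sense that its Zariski closure has dimension $\rk\cF$. For a general point of $h(C)$, the closure in a projective compactification is rationally connected.
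\end{theorem}

The theorem is stated in \cite{kst} for projective $Z$ and foliations that are regular along the curve; our form follows by compactifying. Taking $\cF=T_X$, we see that a variety with a 1-large family is rationally connected. It is then simply connected, and so are its big open subsets.

Next, let $W$ be a vector space, and let $H\subset\GL(W)$ be a connected reductive subgroup with Lie algebra $\fh$. An \emph{$H$-structure} on a complex manifold of dimension $\dim W$ is a holomorphic reduction of its frame bundle to $H$. It is \emph{flat} if it is locally isomorphic to the translation-invariant one on $W$. The \emph{prolongations} of $\fh$ are
\[
\fh^{(k)}=(\Sym^{k+1}W^\vee\otimes W)\cap(\Sym^kW^\vee\otimes\fh).
\]
Two torsion-free $H$-connections differ by a section of the bundle associated to $\fh^{(1)}$.

\begin{theorem}[{\cite{guillemin}, see also \cite{hm}}]\label{thm:guillemin}
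An $H$-structure has holomorphic \emph{structure tensors} $t_0,t_1,\ldots$, each defined when the earlier ones vanish, and preserved by isomorphisms. The tensor $t_k$ is a section of the bundle associated to a subquotient of the $H$-module $\bigwedge^2W^\vee\otimes\Sym^kW^\vee\otimes W$. If $t_0=0$, then torsion-free $H$-connections exist locally. If $\fh^{(2)}=0$ and all $t_k$ vanish, then the structure is flat.
\end{theorem}

\begin{theorem}[{Cartan, Kobayashi--Nagano, see \cite[Theorem 1.1, \S3.1]{fh}}]\label{thm:cartan}
Suppose that $\fh$ acts irreducibly on $W$, and that $\fh^{(1)}\neq0$. Then, one of the following holds.
\begin{enumerate}
\item[(i)] $\fh$ is $\mathfrak{gl}(W)$, $\mathfrak{sl}(W)$, $\mathfrak{sp}(W)$, or $\mathfrak{csp}(W)$.
\item[(ii)] $\fh$ is the linear isotropy algebra of a symmetric space $S$. In this case, $\fh^{(2)}=0$, and the Lie algebra $\fs=W\oplus\fh\oplus\fh^{(1)}$ of polynomial vector fields on $W$ is that of $\Aut(S)$, acting on the open cell $W\subset S$.
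\end{enumerate}
\end{theorem}

\section{Obstructions to balancedness}\label{sec:obstructions}

In this section, we work out the consequences of a quotient of small slope and of a reductive structure group. We then specialize the latter to symmetric spaces.

\subsection{Quotients of the tangent bundle}

\begin{proposition}\label{prop:quotient}
Suppose that $\cM$ is connected, and that $\cQ=T_X/\cF$ is an $N_r$-isolated quotient.
\begin{enumerate}
\item[(a)] $\cQ$ is $N_r$-stable.
\item[(b)] If $\cF\neq0$, then $\mu_{\min}(f^*\cF)>\mu_{\max}(f^*\cQ)+2g$.
\item[(c)] For any divisor $D$ on $C$, we have $H^1(f^*T_X(-D))=0$ if and only if $H^1(f^*\cQ(-D))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) holds because the quotients of $\cQ$ are quotients of $T_X$. For (b), let $\cF/\cF'$ be a quotient of $\cF$. Then, $T_X/\cF'$ is an extension of $\cQ$ by $\cF/\cF'$, and has slope at least $\mu(\cQ)+N_r$. The same bound therefore holds for $\cF/\cF'$. By Corollary \ref{cor:GM},
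\[
\mu_{\min}(f^*\cF)\ge\mu(\cQ)+N_r-2r\qquad\text{and}\qquad\mu_{\max}(f^*\cQ)\le\mu(\cQ)+2r,
\]
and we have $N_r>4r+2g$.

In (c), the ``only if'' direction is clear. If $H^1(f^*\cQ(-D))=0$, then $\mu(\cQ)-\deg D\ge g-1$. By (b), $\mu_{\min}(f^*\cF(-D))>3g-1$, so $H^1(f^*\cF(-D))=0$ as well.
\end{proof}

\subsection{Reductive structure groups}

\begin{proposition}\label{prop:minuscule}
Let $C=\bP^1$, let $H$ be connected and reductive, and suppose that $f^*P$ is a general $H$-bundle. Then, $f^*P$ is induced from $\cO(1)$ by the dominant minuscule cocharacter representing its topological type. In particular, every associated vector bundle splits as in \eqref{eq:splitting}.
\end{proposition}

\begin{proof}
The stack $\Bun_H(\bP^1)$ is smooth, with components indexed by $\pi_1(H)$. If $\lambda$ is minuscule, then the adjoint bundle of the $H$-bundle induced by $\lambda$ has summands of degree at least $-1$, hence has no $H^1$. This $H$-bundle is therefore a dense open point of its component.
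\end{proof}

\subsection{Symmetric spaces}

Write $B(a,e)$ for the balanced bundle of rank $a$ and degree $e$ on $\bP^1$. We abbreviate $\cO(2)\oplus\cO(1)^{10}\oplus\cO^5$ to $(2,1^{10},0^5)$, and so on.

\begin{proposition}\label{prop:table}
Let $h\colon\bP^1\to S$ be a general map of degree $d>0$ to a symmetric space. Then, $h^*T_S$ is as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
S&d&h^*T_S\\\hline
\Gr(a,a+b),\ a,b\ge2&\text{any}&B(a,d)\otimes B(b,d)\\
\mathrm{LG}(a,2a),\ a\ge3&\text{any}&\Sym^2B(a,d)\\
\mathrm{OG}(a,2a),\ a\ge5&\text{any}&\bigwedge^2B(a,2d)\\\hline
\text{quadric of dimension }a\ge3&2k&(0^a)\otimes\cO(2k)\\
&2k+1&(2,1^{a-2},0)\otimes\cO(2k)\\\hline
E_6/P_1&4k&(0^{16})\otimes\cO(3k)\\
&4k+1&(2,1^{10},0^5)\otimes\cO(3k)\\
&4k+2&(2^8,1^8)\otimes\cO(3k)\\
&4k+3&(3^5,2^{10},1)\otimes\cO(3k)\\\hline
E_7/P_7&3k&(0^{27})\otimes\cO(2k)\\
&3k+1&(2,1^{16},0^{10})\otimes\cO(2k)\\
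&3k+2&(2^{10},1^{16},0)\otimes\cO(2k)
\end{array}
\]
\end{proposition}

\begin{proof}
Write $S=\Gamma/\Gamma_o$, with $\Gamma$ simple and simply connected, and let $L$ be the Levi quotient of $\Gamma_o$. Then, $T_S$ is associated to the $L$-bundle $P$ induced by $\Gamma\to S$. The Atiyah bundle of $\Gamma\to S$ is trivial and surjects onto $\At(P)$, so $H^1(h^*\At(P))=0$. By Lemma \ref{lem:KS} and Proposition \ref{prop:minuscule}, $h^*P$ is given by the minuscule cocharacter of class $d\in\pi_2(S)\cong\pi_1(L)$.

In the first three rows, it follows that the tautological bundles pull back to balanced bundles, and $T_S$ is the stated tensor construction. In the other cases, $L$ modulo its center is the adjoint group of $\mathfrak{so}_a$, $\mathfrak{so}_{10}$, and $\mathfrak e_6$, respectively. The class of a line in its fundamental group has order $2$, $4$, and $3$. The minuscule coweights representing the non-zero multiples of this class grade the isotropy representation with dimensions
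\[
(1,a-2,1);\qquad(1,10,5),\ (8,8),\ (5,10,1);\qquad(1,16,10),\ (10,16,1).
\]
The twist is fixed by $\deg h^*T_S$, which equals $ad$, $12d$, and $18d$, respectively.
\end{proof}

\begin{corollary}\label{cor:strict}
For every symmetric space, \eqref{eq:expected} is strict for rational curves of degree $d$ whenever $d+1$ is sufficiently divisible.
\end{corollary}

\begin{proof}
For such $d$, the table shows that there is an integer $u$ for which $h^*T_S$ has slope at least $u$ and a summand of degree $u-1$.
\end{proof}

\section{Reduction of structure group}\label{sec:reduction}

In this section, we prove Theorem \ref{thm:main}. We first find the Atiyah bundle of the reduction, and then the reduction itself.

\subsection{The positive part of the Atiyah bundle}

\begin{situation}\label{sit:main}
Let $\cE$ be torsion-free of rank $m$, write $N=N_m$, and suppose that $\cM$ is $N$-large. Let $X^\circ$ be a big open set over which $\cE$ is locally free and the $\cE_i$ of Corollary \ref{cor:GM}(a) are subbundles. Let $\rho\colon P_0\to X^\circ$ be the bundle of frames adapted to this filtration. Its structure group is a parabolic subgroup $G\subset\GL_m$. Write $\cA=\At(P_0)$, and set
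\[
a=2(g+m-1),\qquad b=a+2(m^2+1),\qquad c=m^2(b+2m-2).
\]
\end{situation}

These constants satisfy
\begin{equation}\label{eq:constants}
b+c=2g(m^2+1)+2m^4+4m^3+2m<N.
\end{equation}
The bundle $\ad(P_0)$ has rank at most $m^2$, and is filtered with graded pieces $\Hom(\cE_j/\cE_{j-1},\cE_i/\cE_{i-1})$ for $i\le j$. By Corollary \ref{cor:GM}(a),
\begin{equation}\label{eq:ad}
\mu_{\min}(f^*\ad(P_0))\ge-(2m-2).
\end{equation}

\begin{lemma}\label{lem:small_quotient}
In Situation \ref{sit:main}, let $R$ be a quotient bundle of $f^*\cA$ of slope at most $b$. Then, the cokernel of $f^*\ad(P_0)\to R$ is a torsion sheaf of length less than $N$. In particular, $\rk R\le m^2$.
\end{lemma}

\begin{proof}
Let $I$ and $K$ be the image and cokernel, of ranks $i\le m^2$ and $k$. By \eqref{eq:ad},
\[
\deg K=\deg R-\deg I\le b(i+k)+(2m-2)i\le bk+c.
\]
On the other hand, $f^*T_X$ surjects onto $K$ by \eqref{eq:atiyah}, so $\deg K\ge Nk$. By \eqref{eq:constants}, we must have $k=0$, and then $K$ has length at most $c<N$.
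\end{proof}

\begin{proposition}\label{prop:algebroid}
In Situation \ref{sit:main}, there are a big open set $U\subset X^\circ$ and a subbundle $\cG\subset\cA|_U$ with the following properties.
\begin{enumerate}
\item[(a)] $\mu_{\min}(f^*\cG)>2(g+m)$ and $\deg f^*(\cA/\cG)\le m^2b$.
\item[(b)] $\cG$ is closed under the Lie bracket.
\item[(c)] $\cG\to T_U$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:small_quotient}, at most $m^2$ of the Harder--Narasimhan slopes of $f^*\cA$ are less than or equal to $b$. One of the $m^2+1$ intervals
\[
(a+2j,\,a+2j+2],\qquad0\le j\le m^2,
\]
therefore contains no slope. Fix such a $j$, and let $S_f\subset f^*\cA$ be the term of the filtration comprising the slopes greater than $a+2j+2$. All slopes of $R=f^*\cA/S_f$ are at most $a+2j$. By Lemma \ref{lem:small_quotient}, $\rk R\le\rk\ad(P_0)$, so $S_f\neq0$.

If $R=0$, then take $\cG=\cA$. Otherwise, apply Lemma \ref{lem:descent} to a torsion-free extension of $\cA$ to $X$. We obtain a saturated subsheaf $\cG\subset\cA$ with $f^*\cG=S_f$, and (a) follows.

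By the Leibniz rule, the bracket induces an $\cO$-linear map $\bigwedge^2\cG\to\cA/\cG$. Its pullback under $f$ vanishes, because $2\mu_{\min}(S_f)>\mu_{\max}(R)$. This proves (b).

Finally, let $\cK$ be the cokernel of $\cG\to T_{X^\circ}$, which is also the cokernel of $\ad(P_0)\to\cA/\cG$. By Lemma \ref{lem:small_quotient}, $f^*\cK$ is supported at fewer than $N$ points. A general $f$ meets any given prime divisor in at least $N$ points, so the support of $\cK$ contains no divisor. Let $U$ be the complement of this support and of the locus where $\cG$ is not a subbundle.
\end{proof}

\subsection{Integration}

The subbundle $\rho^*\cG\subset T_{P_0}$ is a foliation, whose leaves will be the desired reductions. Theorem \ref{thm:BM} does not apply to it directly, because $f$ need not lift to $P_0$. We pass to a twisted form of $P_0\times U$, to which $f$ lifts canonically.

\begin{proposition}\label{prop:integration}
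Let $\cG$ be as in Proposition \ref{prop:algebroid}. Then, there is a reduction $P\subset P_0|_U$ to a connected algebraic subgroup $H\subset G$, such that $\At(P)=\cG$. The leaves of $\rho^*\cG$ are the translates $P\gamma$, for $\gamma\in G$.
\end{proposition}

\begin{proof}
Restrict $P_0$ to $U$. By Proposition \ref{prop:algebroid}(b), $\rho^*\cG$ is a regular, $G$-invariant foliation on $P_0$. Consider
\[
Z=(P_0\times P_0)/G,
\]
the smooth quasi-projective variety of triples $(x,y,\phi)$, where $x,y\in U$ and $\phi\colon\cE|_y\to\cE|_x$ is an isomorphism preserving the filtrations. The foliation $\rho^*\cG\oplus0$ on $P_0\times P_0$ descends to $Z$. As a vector bundle, the resulting foliation is the pullback of $\cG$ under $(x,y,\phi)\mapsto x$. Its pullback under
\[
C\to Z,\qquad p\mapsto(f(p),f(p),\mathrm{id}),
\]
is thus $f^*\cG$, which is ample. By Theorem \ref{thm:BM}, it has an algebraic leaf. The point $y$ is constant on this leaf, and a choice of adapted frame at $y$ identifies the corresponding fiber of $Z$, with its foliation, with $(P_0,\rho^*\cG)$. Hence, $\rho^*\cG$ has an algebraic leaf $P$.

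The Zariski closure of $P$ in $P_0$ is irreducible and invariant under the foliation, and has the same dimension as $P$. In a foliation chart, it is therefore the preimage of a discrete subset of the transversal. It is thus a single leaf, so $P$ is a smooth, closed subvariety of $P_0$. In particular,
\[
H=\{\gamma\in G:P\gamma=P\}
\]
is an algebraic subgroup.

By Proposition \ref{prop:algebroid}(c), every leaf submerses onto an open subset of $U$. Two leaves meeting the same fiber of $\rho$ are translates of each other, so their images coincide. As $U$ is connected, $P\to U$ is smooth and surjective. If $u$ and $u\gamma$ both lie in $P$, then the leaves $P$ and $P\gamma$ meet, so $\gamma\in H$. Therefore, $P$ is a principal $H$-bundle, and $\At(P)=\cG$ by construction.

Finally, if $H^\circ$ is the identity component of $H$, then $P/H^\circ\to U$ is a connected finite \'etale cover. Because $U$ is simply connected, $H=H^\circ$.
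\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be as in Proposition \ref{prop:integration}. By Proposition \ref{prop:algebroid}(a), we have $H^1(f^*\At(P))=0$. Conclude by Lemma \ref{lem:KS}.
\end{proof}

\begin{remark}
The bound must depend on both $m$ and $g$. Indeed, if $g\ge2$ and $f^*\cE$ is a general vector bundle, then a dimension count gives $-K_X\cdot\beta>m^2(g-1)$.
\end{remark}

\section{Stable sheaves}\label{sec:stable}

In this section, we identify the group constructed in \S\ref{sec:reduction} when $\cE$ is $N_m$-stable.

\subsection{The holonomy group}

Assume that we are in Situation \ref{sit:main}, and that $\cE$ is $N$-stable. Let $P$ and $H$ be as in Proposition \ref{prop:integration}. The filtration $\cE_\bullet$ is now trivial, so $G=\GL_m$ and $\ad(P_0)=\End(\cE)$. By Corollary \ref{cor:GM}(b),
\begin{equation}\label{eq:End}
\mu_{\max}(f^*\End(\cE))\le2m-2.
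\end{equation}

\begin{lemma}\label{lem:reductive}
$H$ is reductive, and acts irreducibly on $\bC^m$.
\end{lemma}

\begin{proof}
Let $\fu\subset\fh$ be the Lie algebra of the unipotent radical of $H$, and let $\cU\subset\ad(P)$ be the associated subbundle. Suppose that $\fu\neq0$. The group $H$ acts trivially on $\det(\fh/\fu)$, and $\End(\cE)/\ad(P)=\cA/\cG$. By Proposition \ref{prop:algebroid}(a),
\[
\deg f^*\cU=\deg f^*\ad(P)=-\deg f^*(\cA/\cG)\ge-m^2b.
\]
By \eqref{eq:End}, every subbundle of $f^*\cU$ has degree at most $m^2(2m-2)$. Every quotient bundle thus has degree at least $-c$, and so $\mu_{\min}(f^*\cU)\ge-c$.

Let $\cE'$ be the image of $\cE\to\Hom(\cU,\cE)$. It is non-zero because $\fu\neq0$. It has rank less than $m$, because $\fu$ annihilates a non-zero vector. It extends to a quotient of $\cE$ on $X$, of slope
\[
\mu(\cE')\le\mu_{\max}(f^*\cE)+c\le\mu(\cE)+(2m-2)+c<\mu(\cE)+N.
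\]
This contradicts $N$-stability, so $H$ is reductive. If the action were reducible, then $\cE|_U$ would be a direct sum, which again contradicts stability.
\end{proof}

\begin{lemma}\label{lem:minimal}
Let $P'$ be a reduction of $P_0$, over a big open set, to a reductive subgroup $H'$. Then, $H'$ contains a conjugate of $H$.
\end{lemma}

\begin{proof}
We may assume that $P$ and $P'$ are defined over the same open set. Because $H'$ is reductive, $\cA/\At(P')=\End(\cE)/\ad(P')$ is a direct summand of $\End(\cE)$. By \eqref{eq:End} and Proposition \ref{prop:algebroid}(a), the map $\cG\to\cA/\At(P')$ is zero. Hence, $P'$ is a union of leaves of $\rho^*\cG$. It contains some $P\gamma$, and then $\gamma^{-1}H\gamma\subset H'$.
\end{proof}

Lemmas \ref{lem:reductive} and \ref{lem:minimal}, together with Proposition \ref{prop:minuscule}, prove Theorem \ref{thm:stable}.

\subsection{Projective spaces}

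\begin{proof}[Proof of Corollary \ref{cor:Pr}]
We have $d\ge m^2N_m$, so Theorem \ref{thm:stable} applies by Lemma \ref{lem:large}. Suppose that $m$ is a prime not dividing $c_1(\cE)$. We show that $H=\GL_m$.

By irreducibility, the center of $H$ consists of scalars, and the derived group $H_1$ acts irreducibly. Because $c_1(\cE)\neq0$, we have $H\not\subset\SL_m$, so $H=\bC^*\cdot H_1$. If $\bC^*\cap H_1$ were trivial, then the determinant would be the $m$-th power of a character of $H$, and $m$ would divide $c_1(\cE)$. Hence, the center of $H_1$ has order $m$. Moreover, $H_1$ is almost simple, because $m$ is prime. If $m\le3$, then $H_1=\SL_m$ is the only possibility. If $m\ge5$, then the order of the center shows that $H_1$ has type $A_{l-1}$ with $m\mid l$. Its non-trivial representations have dimension at least $l$, so again $H_1=\SL_m$.
\end{proof}

\section{Tangent bundles}\label{sec:tangent}

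In this section, we prove Theorems \ref{thm:tangent} and \ref{thm:count}. The point is that very few groups can occur as the holonomy group of an isolated quotient of $T_X$.

\subsection{The holonomy group of an isolated quotient}

\begin{situation}\label{sit:tangent}
Suppose that $\cM$ is $N_r$-large, and that $\cQ=T_X/\cF$ is an $N_r$-isolated quotient of rank $q$. Write $W=\bC^q$. By Proposition \ref{prop:quotient}(a), Theorem \ref{thm:stable} applies to $\cQ$. Let $H\subset\GL(W)$ be its holonomy group. Let $U$ be a big open set over which $\cF\subset T_X$ is a subbundle and the reduction $P$ is defined.
\end{situation}

By largeness and Corollary \ref{cor:GM}(b), we have
\begin{equation}\label{eq:Q}
\mu_{\min}(f^*\cQ)\ge N_r>2r>\mu_{\max}(f^*\cQ)-\mu_{\min}(f^*\cQ).
\end{equation}

\begin{lemma}\label{lem:basic}
In Situation \ref{sit:tangent}, $\cF$ is a foliation. Locally on $U$, in the analytic topology, $P$ is the pullback of an $H$-structure on the space of leaves. All structure tensors of this $H$-structure vanish.
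\end{lemma}

\begin{proof}
The first two claims are trivial if $\cF=0$. Otherwise, the bracket $\bigwedge^2\cF\to\cQ$ vanishes by Proposition \ref{prop:quotient}(b), so $\cF$ is a foliation. Its Bott connection on $\cQ$, given by $\nabla_v\overline w=\overline{[v,w]}$, is an $\cO$-linear lift of $\cF$ to the Atiyah bundle of the frame bundle of $\cQ$. Projecting modulo $\At(P)$, we obtain a map
\[
\cF\to\End(\cQ)/\ad(P).
\]
The target is a direct summand of $\End(\cQ)$, so this map is zero by \eqref{eq:Q} and Proposition \ref{prop:quotient}(b). Thus, the Bott connection preserves $P$. In a foliation chart $\varphi\colon V\times V'\to V$, we have $\cQ=\varphi^*T_V$, and the Bott connection is the trivial one along $V'$. It follows that $P$ is pulled back from an $H$-structure on $V$.

The transition maps between the local leaf spaces $V$ preserve these structures. Hence, if $t_0,\ldots,t_{k-1}$ vanish, then the tensors $\varphi^*t_k$ glue to a holomorphic section over $U$. Because $H$ is reductive, it is a section of a direct summand of $\bigwedge^2\cQ^\vee\otimes\Sym^k\cQ^\vee\otimes\cQ$. The pullback of this bundle under $f$ has
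\[
\mu_{\max}\le\mu_{\max}(f^*\cQ)-(k+2)\mu_{\min}(f^*\cQ)<0,
\]
by \eqref{eq:Q}. The section vanishes on a general curve, so $t_k=0$.
\end{proof}

\begin{proposition}\label{prop:transverse}
In Situation \ref{sit:tangent}, suppose that $H\neq\GL(W)$. Then, there are a symmetric space $S$ and a smooth morphism $\pi\colon U\to S$ with $\ker d\pi=\cF$. If $\cF=0$, then $X\cong S$.
\end{proposition}

\begin{proof}
We first claim that $\fh^{(1)}\not\subset W^\vee\otimes\mathfrak{sl}(W)$. By Lemma \ref{lem:basic}, torsion-free $H$-connections exist on the local leaf spaces $V$, after shrinking. If the claim were false, then all of them would induce the same connection on $\det T_V$. These would glue to a holomorphic connection on $\det\cQ|_U$, which is impossible because $\deg f^*\cQ>0$.

In particular, $\fh^{(1)}\neq0$, and Theorem \ref{thm:cartan} applies. The claim rules out $\mathfrak{sl}(W)$ and $\mathfrak{sp}(W)$. It also rules out $\mathfrak{csp}(W)$ when $q\ge4$, for then $\mathfrak{csp}(W)^{(1)}=\mathfrak{sp}(W)^{(1)}$. Indeed, if a vector field multiplies the symplectic form $\omega$ by a function $\psi$, then $d\psi\wedge\omega=0$, so $\psi$ is constant. When $q=2$, we have $\mathfrak{csp}(W)=\mathfrak{gl}(W)$. We are therefore in case (ii) of Theorem \ref{thm:cartan}, for some symmetric space $S$. By Theorem \ref{thm:guillemin}, the $H$-structures on the local leaf spaces are flat.

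In flat coordinates, an infinitesimal automorphism is a vector field whose Jacobian takes values in $\fh$. Because $\fh^{(2)}=0$, these are exactly the elements of $\fs=W\oplus\fh\oplus\fh^{(1)}$. Their pullbacks form a local system of Lie algebras inside the sheaf of holomorphic sections of $\cQ|_U$. As $U$ is simply connected, this local system is constant, and we obtain a surjection
\[
\fs\otimes\cO_U\to\cQ|_U.
\]
It is algebraic, because holomorphic sections of $\cQ$ over $U$ extend to sections of $\cQ^{\vee\vee}$ over $X$.

Let $\pi$ be the morphism from $U$ to the Grassmannian of $\fs$ that sends $x$ to the kernel of $\fs\to\cQ|_x$. Embed $S$ in the same Grassmannian by its isotropy subalgebras. In a chart, $\pi$ is the composition of $\varphi$, an open embedding $V\subset W\subset S$, and an automorphism of $\fs$. The translates of $S$ under $\Aut(\fs)$ are finitely many disjoint copies of $S$, and $U$ is connected. Thus, $\pi$ is a smooth morphism to one of them, with $\ker d\pi=\cF$.

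If $\cF=0$, then $\fs$ is a Lie algebra of vector fields on $X$, and integrates to an action of a simply connected simple group $\Gamma$. The orbit of a point of $U$ is open, and the Lie algebra of its stabilizer is the parabolic subalgebra of a point of $S$. The orbit is therefore isomorphic to $S$. Being compact, it is all of $X$.
\end{proof}

\subsection{Interpolation revisited}

\begin{proof}[Proof of Theorem \ref{thm:count}]
We are in Situation \ref{sit:tangent}. By Proposition \ref{prop:quotient}(c), $n_{\max}$ is the largest degree of a general effective divisor $D$ for which $H^1(f^*\cQ(-D))=0$. By Riemann--Roch, $n_{\max}\le\lfloor\mu(\cQ)\rfloor+1-g$.

Suppose that $H=\GL(W)$, so that $f^*\cQ$ is a general vector bundle. Let $D$ have degree $\lfloor\mu(\cQ)\rfloor+1-g$. The vanishing $H^1(E(-D))=0$ holds when $E$ is a direct sum of general line bundles of degrees $\lfloor\mu(\cQ)\rfloor$ and $\lceil\mu(\cQ)\rceil$. It therefore holds for $f^*\cQ$, and we are in case (a).

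Otherwise, Proposition \ref{prop:transverse} provides $\pi$. We have $H^1(f^*\cF)=0$ by Proposition \ref{prop:quotient}(b), so $\Mor(C,U)\to\Mor(C,S)$ is smooth at $f$. Hence, $\pi\circ f$ is a general map to $S$, and Proposition \ref{prop:table} applies when $C=\bP^1$. We are in case (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangent}]
Write $N=N_r$. If $T_X$ is $N$-stable, then (a) or (b) holds by Theorem \ref{thm:count}. Suppose that it is not. Among the quotients of $T_X$ of rank less than $r$, choose one $\cQ=T_X/\cF$ of least slope. Then, $\cQ$ is semistable, and
\[
3rN\le\mu(\cQ)<\mu(T_X)+N.
\]
Arguing as in Proposition \ref{prop:quotient}(b), every quotient of $\cF$ other than $\cF$ itself has slope at least $\mu(\cQ)$. We also have
\[
\mu(\cF)-\mu(\cQ)=\frac{r}{\rk\cF}\,\bigl(\mu(T_X)-\mu(\cQ)\bigr)>-rN.
\]
By Corollary \ref{cor:GM},
\[
2\mu_{\min}(f^*\cF)\ge2\bigl(\mu(\cQ)-rN-2r\bigr)>\mu(\cQ)+2r\ge\mu_{\max}(f^*\cQ).
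\]
Therefore, $\cF$ is closed under the bracket, and $f^*\cF$ is ample. By Theorem \ref{thm:BM}, the leaf through a general point of $X$ is algebraic. Sending a general point to the closure of its leaf defines a rational map $X\dashrightarrow B$ onto a subvariety of the Chow variety, with $T_{X/B}=\cF$. Thus, (c) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
In (a), we have $d\ge r^2N_r\ge r(N_r+2r)$. By Lemma \ref{lem:large}(b), the family is $N_r$-large and $T_X$ is $N_r$-stable, so Theorem \ref{thm:count} gives the first claim. Two free rational curves can be moved to meet and then smoothed, so their degrees form a semigroup. This semigroup contains all large multiples of its greatest common divisor. By Lemma \ref{lem:large}(c), each of its sufficiently large elements is the degree of a connected family, which gives the second claim. Part (b) is Corollary \ref{cor:strict}.
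\end{proof}

\end{document}
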